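\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\pr}{\mathrm{pr}}

\title[Irrationality and factorization types]{Irrationality of power series whose coefficients depend on the factorization type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J72 (primary), 11N37, 11B30 (secondary)}

\begin{document}

\begin{abstract}
Let $f$ be an integer-valued arithmetic function of polynomial growth, whose value at $n$ depends only on the exponents in the prime factorization of $n$ and on the residues of the corresponding primes to a fixed modulus. We show that for every integer $b$ with $|b|\geq 2$, the series $\sum_{n} f(n)/b^n$ is rational only when $f$ is eventually periodic. A similar result holds in Pisot bases. No additivity, multiplicativity, positivity or divisibility is assumed of $f$. This determines all rational linear relations between such constants, and it proves the conjecture of Erd\H{o}s on the irrationality of $\sum_{n \in A} 1/(2^n-1)$ for every infinite set $A$ defined by factorization types. The proof combines a cancellation identity built from arithmetic Kakeya sets with a correlation estimate of Tao and Ter\"av\"ainen.
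\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the arithmetic nature of the series
\begin{equation}\label{series}
\sum_{n=1}^\infty \frac{f(n)}{b^n}
\end{equation}
when $f(n)$ can be read off from the shape of the prime factorization $n = p_1^{e_1} \cdots p_k^{e_k}$. The basic examples are
$$ \omega(n) \coloneqq k, \qquad \Omega(n) \coloneqq e_1 + \dots + e_k, \qquad \tau(n) \coloneqq (e_1+1) \cdots (e_k+1).$$
We shall treat the following class, whose name we borrow from its function field counterpart in~\cite{rodgers}.

\begin{definition}[Factorization functions]
Let $q \in \N$. Two natural numbers have the same \emph{type} modulo $q$ if their prime factorizations can be written as $p_1^{e_1} \cdots p_k^{e_k}$ and $(p'_1)^{e_1} \cdots (p'_k)^{e_k}$ with $p_i \equiv p'_i \pmod q$ for all $i$. A \emph{factorization function} modulo $q$ is a function on $\N$ that depends only on the type modulo $q$. We write $\mathcal F$ for the set of all $f \colon \N \to \Z$ that are factorization functions to some modulus and obey $|f(n)| \leq Cn^C$ for some $C$.
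\end{definition}

When $q=1$, the type is just the multiset of exponents. The class $\mathcal F$ is closed under sums, products, Dirichlet convolution, and the operations $f \mapsto 1_{l \mid n} f(n/l)$. It contains every eventually periodic integer sequence, the M\"obius and Liouville functions, the divisor functions $\tau_k$, the number of representations as a sum of two squares, and the numbers of ordered and of unordered factorizations. It also contains many functions with no algebraic structure, such as $\tau(\tau(n))$, or $g(\Omega(n))$ for an arbitrary integer sequence $g$ of at most exponential growth.

\subsection{A classification result}

If $f$ is eventually periodic, then~\eqref{series} is rational. Our main result is that within $\mathcal F$ there are no other examples.

\begin{theorem}[Classification of rational values]\label{main}
Let $f \in \mathcal F$, and let $b$ be an integer with $|b| \geq 2$. Then~\eqref{series} is rational if and only if $f$ is eventually periodic.

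More generally, let $\beta$ be a real algebraic integer with $|\beta|>1$, all of whose other conjugates lie in the open unit disc. Then $\sum_{n} f(n)\beta^{-n}$ lies in $\Q(\beta)$ if and only if $f$ is eventually periodic.
\end{theorem}

For $q=1$ the conclusion is that~\eqref{series} is irrational unless $f(2)=f(3)=f(4)=\cdots$, since every non-empty multiset of exponents is realized by arbitrarily large integers that are $1$ modulo any given period.

The case $f=\tau$, $b \geq 2$ is a theorem of Erd\H{o}s~\cite{erdos}. He used the Chinese remainder theorem to make many consecutive values of $\tau$ divisible by high powers of $b$. This method was extended to negative bases by Vandehey~\cite{vandehey}, to linear combinations of the $\tau_k$ by Luca and Tachiya~\cite{luca}, and to further Lambert series by Duverney and Tachiya~\cite{duverney}; see also~\cite{tachiya} for some Lambert series in Pisot bases. It relies on divisibility properties that already fail for $\omega$. The irrationality of $\sum_n \omega(n)/2^n$~\cite[Problem \#69]{bloom} was obtained by Pratt~\cite{pratt} under a prime tuples conjecture, and then unconditionally by Tao and Ter\"av\"ainen~\cite{TT}, who also indicate how to treat $\Omega$ and other bases. Their paper is the starting point for ours.

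We now describe the proof for $b=2$. If~\eqref{series} is rational, then after rescaling $f$ all the tails $\sum_{h \geq 1} f(m+h)/2^h$ are integers. The key idea that we take from~\cite[\S 5]{TT} is to dilate many tails by different primes, and to add them with signs so that their first $K$ terms cancel. In~\cite{TT} this is done with $2^K$ tails indexed by a cube. That number exactly offsets the decay of the weights $2^{-h}$, and the remaining sum is then analyzed using the additivity of $\omega$. We instead obtain the cancellation from at most $\exp(K/\log^3 K)$ tails, by taking products of the arithmetic Kakeya sets of Green and Ruzsa~\cite{GR}. The remaining sum is then small for trivial reasons, and no structure of $f$ is needed to control it.

We use this identity twice. First we plant a large value of $f$ at one of the uncancelled positions, much as in~\cite{pratt}. This leads to a self-improving inequality, which shows that away from a sparse set $f$ grows more slowly than any iterated logarithm. That step alone disposes of $\omega$, $\Omega$ and $\tau$, without any correlation estimates. For such slowly growing $f$, the identity becomes a linear relation between values of $f$ at different linear forms. The two-point correlation estimate of~\cite{TT}, which builds on work of Pilatte~\cite{pilatte}, then shows that $f$ is essentially constant on typical types. Finally we reach an arbitrary type by surrounding an integer of that type with typical neighbors.

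\begin{remark}
Two prominent questions in this area are not settled here: the irrationality of $\sum_n \varphi(n)/2^n$~\cite[Problem \#249]{bloom}, and that of $\sum_{n \in A} 1/(2^n-1)$ for an arbitrary infinite set $A$~\cite[Problem \#257]{bloom}. For the first, one would have to cancel about $\log m$ terms of the tail at $m$, far more than our identity can. For the second, the coefficients have no symmetry under dilation. Our methods also say nothing about transcendence.
\end{remark}

\begin{remark}\label{growth-remark}
Some growth hypothesis is necessary. Indeed, \emph{every} real number $\xi$ equals $\sum_n f(n)/2^n$ for some integer-valued factorization function $f$ modulo $1$ with $|f(n)| \leq 2^{o(n)}$. To see this, let $n_1 < n_2 < \cdots$ be the integers of the form $2^a6^c$ with $a,c \geq 0$. Each is the least integer of its type, and $n_{i+1}/n_i \to 1$. The sum $\xi_i$ of $2^{-n}$ over the type of $n_i$ lies in $[2^{-n_i}, 2^{1-n_i}]$. Choose integers $f_i$ successively so that $|\xi - \sum_{k \leq i} f_k \xi_k| \leq \xi_i/2$. Then $|f_{i+1}| \leq 2^{n_{i+1}-n_i}+1$, and we may take $f = f_i$ on the type of $n_i$ and $f=0$ on all other types.
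\end{remark}

\subsection{Some applications}

Since $\mathcal F$ is an additive group, Theorem~\ref{main} determines all linear relations between the constants~\eqref{series}.

\begin{corollary}[Linear independence]
Let $b$ be an integer with $|b| \geq 2$, and let $f_1,\dots,f_k \in \mathcal F$. The numbers $1$ and $\sum_n f_i(n)/b^n$ for $1 \leq i \leq k$ are linearly independent over $\Q$ if and only if no non-trivial integer combination of the $f_i$ is eventually periodic. For instance, $1$ and the numbers
$$ \sum_{n=1}^\infty \frac{\omega(n)^i\, \Omega(n)^j\, \tau(n)^k}{b^{ln}} \qquad (i,j,k \geq 0,\ i+j+k \geq 1,\ l \geq 1)$$
are linearly independent over $\Q$.
\end{corollary}

\begin{proof}
Only the example needs comment. Suppose that
$$f(n) = \sum_{l \mid n} P_l(\omega(n/l), \Omega(n/l), \tau(n/l))$$
is eventually periodic, where the $P_l$ are integer polynomials without constant term, finitely many of them non-zero. Let $l$ be minimal with $P_l \neq 0$. Evaluate $f$ at $lm$, where $m>1$ is composed of large primes that are $1$ modulo the period. We find that $P_l$ is constant on the triples $(k,\, e_1+e_2+k-2,\, 2^{k-2}(e_1+1)(e_2+1))$ with $k \geq 2$ and $e_1,e_2 \geq 1$. These triples are Zariski dense, so $P_l=0$, a contradiction.
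\end{proof}

\begin{corollary}[Erd\H{o}s \#257 for unions of types]
Let $A \subset \N$ be an infinite set that is a union of types modulo some $q$. Then $\sum_{n \in A} 1/(b^n-1)$ is irrational for every integer $b$ with $|b| \geq 2$.
\end{corollary}

\begin{proof}
The sum equals~\eqref{series} with $f = 1_A * 1 \in \mathcal F$, and this function is unbounded.
\end{proof}

This covers, for example, every infinite set described by a condition on the exponents $e_1,\dots,e_k$, the set of sums of two squares, and the infinite intersections of such sets with arithmetic progressions.

\subsection{Notation}\label{notation-sec}

We write $X \ll Y$ or $X=O(Y)$ if $|X| \leq CY$, and $X \asymp Y$ if $X \ll Y \ll X$. Implied constants, and the meaning of ``large'', may depend on $f$, $q$ and $\beta$. We write $\log_j$ for the $j$-fold iterated logarithm, $\log^j x$ for $(\log x)^j$, $\|x\|$ for the distance from $x$ to $\Z$, and $e(x)$ for $e^{2\pi i x}$. The letters $p$ and $\ell$ denote primes, $v_p$ is the $p$-adic valuation, and $\Z_p$ is the ring of $p$-adic integers.

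Set $\Gamma \coloneqq (\Z/q\Z)^\times$ and $\phi \coloneqq |\Gamma|$. We factor $n = n^\flat n^\sharp$, where $n^\sharp$ is the product of the primes $p \nmid q$ with $v_p(n)=1$. We call $n$ \emph{regular} if $n^\sharp>1$, and \emph{irregular} otherwise. An irregular number is a divisor of $q$ times a powerful number, so
\begin{equation}\label{irregular}
|\{ n \leq x : n \text{ irregular}\}| \ll x^{1/2}.
\end{equation}
For $\gamma \in \Gamma$, let $\nu_\gamma(n)$ be the number of prime factors of $n^\sharp$ in the class $\gamma$, and put $\vec\nu(n) \coloneqq (\nu_\gamma(n))_{\gamma \in \Gamma}$. A factorization function modulo $q$ can then be written as
$$ f(n) = F(n^\flat, \vec \nu(n)).$$
For $\vec k \in \Z^\Gamma$ we put $[\vec k] \coloneqq \prod_\gamma \gamma^{k_\gamma} \in \Gamma$, so that $n^\sharp \equiv [\vec\nu(n)] \pmod q$.

\section{A cancellation identity}\label{cancel-sec}

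One direction of Theorem~\ref{main} follows by summing geometric series. For the other, we assume from now on that $f \in \mathcal F$ is a factorization function modulo $q$, and that $\xi \coloneqq \sum_n f(n)\beta^{-n}$ lies in $\Q(\beta)$. Multiplying $f$ by a natural number, we may suppose that $\xi \in \Z[\beta]$. We set $f(n) \coloneqq 0$ for $n \leq 0$.

\subsection{Passing to the tails}

For $m \geq 1$, the number
$$ \beta^m \xi - \sum_{n \leq m} f(n) \beta^{m-n} = \sum_{h \geq 1} f(m+h) \beta^{-h}$$
lies in $\Z[\beta]$, so its trace is an integer. Define $\theta_h \coloneqq \beta^{-h}$ for $h \geq 1$, and $\theta_h \coloneqq -\sum_{\beta'} (\beta')^{-h}$ for $h \leq 0$, where $\beta'$ ranges over the other conjugates of $\beta$. (If $\beta$ is a rational integer, then $\theta_h=0$ for $h \leq 0$.) Put
$$ T(m) \coloneqq \sum_{h \in \Z} \theta_h f(m+h).$$
The trace differs from $T(m)$ by the sum of the remaining conjugates of $\beta^m\xi$. Hence for some $\kappa>0$ we have
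\begin{equation}\label{tail}
\|T(m)\| \ll e^{-\kappa m}, \qquad \theta_h \ll e^{-\kappa |h|}.
\end{equation}
As $f$ has polynomial growth, we also have
\begin{equation}\label{truncate}
\sum_{|h| > \log^2 X} |\theta_h f(m+h)| \ll X^{-10} \qquad (1 \leq m \leq X^2).
\end{equation}
Given a non-zero integer $\Delta$, let $h(\Delta) \geq 1$ be minimal with $|\Delta \beta^{-h(\Delta)}| \leq 1/2$. Then
\begin{equation}\label{detect}
\|\Delta \theta_{h(\Delta)}\| \geq \frac{1}{2|\beta|}, \qquad h(\Delta) \asymp \log(2|\Delta|).
\end{equation}

\subsection{Constructing a Kakeya set}

Let $K$ be a large integer, and set
\begin{equation}\label{Q-def}
Q \coloneqq \lfloor \exp(K/\log^3 K) \rfloor.
\end{equation}
For $h \in \Z$ define the projection $\pr_h(r,d) \coloneqq r+hd$. We need a set whose projections are small for $|h| \leq K$ and injective for all other $h$.

\begin{lemma}\label{kakeya}
There is a non-empty set $S$ of integer points in $[-Q,Q] \times [0,Q)$, with distinct second coordinates, such that
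\begin{itemize}
\item[(i)] $|\pr_h(S)| \leq K^{-6}|S|$ for $|h| \leq K$;
\item[(ii)] $\pr_h$ is injective on $S$ for $|h|>K$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k \coloneqq \lceil \log^6 K \rceil$, and let $D$ be the product of the first $\lceil 10 \log k \rceil$ odd primes, so that $D = K^{o(1)}$. The number of squares modulo $D$ is at most $(2/3)^{10\log k} D \leq D/k^4$. Following~\cite[\S 5]{GR}, we consider
$$ S_1 \coloneqq \{ (r,d) : 0 \leq r,d < D,\ r \equiv d^2 \ (\mathrm{mod}\ D)\}.$$
On this set $4(r+hd)+h^2 \equiv (2d+h)^2 \pmod D$. Thus for $|h| \leq k$ we have
$$|\pr_h(S_1)| \leq (k+2)D/k^4 \leq |S_1|/2.$$
We also use $S_0 \coloneqq \{(0,0),(0,1)\}$, for which $|\pr_0(S_0)| = |S_0|/2$.

Form a list $(S^{(j)}, a_j)$, $0 \leq j < J$, containing $\lceil 10 \log K \rceil$ copies of each of the following pairs:
\begin{itemize}
\item $(S_1,a)$, where $a$ is a multiple of $k$ with $|a| \leq K-2D$;
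\item $(S_0,a)$, where $a$ is an integer with $K-2D < |a| \leq K$.
\end{itemize}
Then $J \ll K/\log^5 K$. Let
$$ S \coloneqq \Big\{ \sum_{0 \leq j<J} K^{3j} (r_j - a_j d_j,\, d_j) : (r_j,d_j) \in S^{(j)} \text{ for all } j \Big\}.$$
All coordinates have size at most $K^{3J} < Q$. The second coordinate determines each $d_j$, and hence each $r_j$. So the second coordinates are distinct and $|S| = \prod_j |S^{(j)}|$. The image of the displayed point under $\pr_h$ is
$$\sum_j K^{3j}\, \pr_{h-a_j}(r_j,d_j).$$
If $|h| \leq K$, then $|\pr_{h-a_j}(S^{(j)})| \leq |S^{(j)}|/2$ for at least $10 \log K$ indices $j$. This gives (i).

Now let $|h|>K$, and take two distinct points of $S$. Their images differ by $\sum_j K^{3j} \delta_j$, where $\delta_j=0$ if the $j$th components agree, and otherwise
$$ \tfrac12 |h-a_j| \leq |\delta_j| \leq 2D |h-a_j|.$$
Here we used that $|h-a_j|>2D$ when $S^{(j)}=S_1$. Let $i$ be the largest index at which the components differ. Since $|h-a_j| \leq (2K+1)|h-a_i|$, we have $|\delta_j| \leq K^2|\delta_i|$ for every $j$. The term $j=i$ therefore dominates the sum, and (ii) follows.
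\end{proof}

\subsection{Selecting primes and signs}

\begin{proposition}\label{config}
Let $K$ be large, and let $p_*$ be any prime. There exist a non-empty set $\mathcal P$ of at most $Q$ primes in $[3Q^4,7Q^4]$, all congruent to $1$ modulo $q$ and different from $p_*$, together with signs $\epsilon_p \in \{-1,+1\}$ and integers $|r_p| \leq Q$ for $p \in \mathcal P$, such that the numbers $u_{p,h} \coloneqq r_p+ph$ have the following properties.
\begin{itemize}
\item[(i)] If $|h| \leq K$ and $u \in \Z$, then $\sum_{p \in \mathcal P:\, u_{p,h}=u} \epsilon_p = 0$.
\item[(ii)] If $K<|h| \leq Q^3$ and $p,p' \in \mathcal P$ are distinct, then $u_{p,h} \not\equiv r_{p'} \pmod{p'}$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $S$ from Lemma~\ref{kakeya}. By the prime number theorem in progressions and averaging, there is an integer $P \in [3Q^4,6Q^4]$ such that, for $\gg |S|/K$ of the points $(r,d) \in S$, the number $p=P+d$ is a prime other than $p_*$ with $p \equiv 1 \pmod q$. For each such $p$ put $r_p \coloneqq r$.

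At most $3K^{-5}|S|$ pairs $(h,u)$ arise as $(h,u_{p,h})$ with $|h| \leq K$. For each subset of our primes, record how many of its members give rise to each pair. The number of possible records is at most
$$(Q+1)^{3K^{-5}|S|} \leq \exp(O(K^{-4}|S|)),$$
which is less than the number of subsets. So two distinct subsets have the same record. Their symmetric difference, with the obvious signs, satisfies (i).

In (ii), the integer $u_{p,h}-u_{p',h}$ is non-zero by Lemma~\ref{kakeya}(ii). It has size at most $2Q+Q^4<p'$, so it is not divisible by $p'$.
\end{proof}

\subsection{Dilating the tails}\label{dilate-sec}

Put $W \coloneqq \prod_{p \in \mathcal P} p^2$, and choose $0 \leq a < W$ with
$$a+r_p \equiv p(p-1)/2 \pmod{p^2} \qquad \text{for all } p \in \mathcal P.$$
For large $n \equiv a \pmod W$ we define the integers
$$ m_p \coloneqq \frac{n+r_p}{p}, \qquad \text{so that} \qquad p(m_p+h) = n+u_{p,h}.$$
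Since $m_p \equiv (p-1)/2 \pmod p$, we have $p \nmid m_p+h$ for $|h| \leq Q^3$. Together with Proposition~\ref{config}(ii), this gives
\begin{equation}\label{coprime}
(m_p+h,W)=1 \qquad (K<|h| \leq Q^3).
\end{equation}

Define $f^-(v) \coloneqq f(v/\ell)$, where $\ell$ is any prime factor of $v^\sharp$ with $\ell \equiv 1 \pmod q$, and set $f^-(v) \coloneqq 0$ if there is no such prime. This does not depend on the choice of $\ell$, and it is a function of $v^\flat$ and $\vec\nu(v)$. We have
\begin{equation}\label{fminus}
f(m_p+h) = f^-(n+u_{p,h}) \qquad (|h| \leq Q^3).
\end{equation}
By Proposition~\ref{config}(i), the terms with $|h| \leq K$ cancel in $\sum_p \epsilon_p T(m_p)$. From~\eqref{tail} we obtain our basic identity
\begin{equation}\label{identity}
\Big\| \sum_{p \in \mathcal P} \sum_{|h|>K} \epsilon_p \theta_h f(m_p+h) \Big\| \ll \sum_{p \in \mathcal P} e^{-\kappa m_p}.
\end{equation}
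We single out one term of this sum. Fix $p_0 \in \mathcal P$, and write
$$ u_0 \coloneqq u_{p_0,K+1}, \qquad m_* \coloneqq m_{p_0}+K+1 = \frac{n+u_0}{p_0}.$$
As $n$ runs through its class modulo $W$, the integer $m_*$ runs through a class modulo $W/p_0$, which is reduced by~\eqref{coprime}. Proposition~\ref{config}(ii) also shows that
\begin{equation}\label{private}
u_{p,h} \neq u_0 \quad \text{for all } (p,h) \in \mathcal P \times \Z \text{ other than } (p_0,K+1).
\end{equation}

\section{A self-improving growth bound}

For $s \geq 2$ let
$$ B(s) \coloneqq \max\big(3,\ \max\{ |f(n)| : n \text{ regular},\ \Omega(n) \leq s\}\big).$$
An integer with $\Omega(n) \leq s$ has the same type as one whose prime factors are all $O(s^2)$. Hence
\begin{equation}\label{apriori}
\log B(s) \ll s \log s.
\end{equation}
In this section we improve this bound drastically.

\begin{proposition}\label{slow}
For every fixed $j \geq 1$, one has $B(s) \leq \log_j s$ for all sufficiently large $s$. In particular, for large $X$,
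\begin{equation}\label{tiny}
|f(n)| \leq \log_6 X \quad \text{for all regular } n \leq X^3.
\end{equation}
\end{proposition}

For $f=\omega$ one has $B(s) \geq \lfloor s \rfloor$, so this already recovers the irrationality of $\sum_n \omega(n)/2^n$.

\subsection{Two standard estimates}

The first is the prime number theorem in progressions, combined with the theorem of Landau and Page; see~\cite[Chapters 14 and 20]{davenport}. One takes $p_*$ to be the largest prime factor of the exceptional conductor if there is one, and any prime larger than $Y$ otherwise.

\begin{lemma}\label{page}
There is an absolute constant $c_0>0$, and for each large $Y$ there is a prime $p_*$, tending to infinity with $Y$, with the following property. If $M \leq \exp(c_0\sqrt{\log Y})$ and $p_* \nmid M$, then each reduced class modulo $M$ contains $\gg Y/(M \log Y)$ primes in $(Y,2Y]$.
\end{lemma}

\begin{lemma}\label{few}
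Let $A_1 \geq 1$ and $A_0$ be integers, and suppose that $1 \leq A_1t+A_0 \leq Z^{3/2}$ for all $t$ in a set of $Z \geq 2$ consecutive integers. Let $k \in \N$. Then, with
$$O(Z^{3/4} + Z (2/3)^k \log^2 Z)$$
exceptional values of $t$, the number $A_1t+A_0$ is regular and has $\Omega(A_1t+A_0) \leq \Omega((A_1,A_0))+2k$.
\end{lemma}

\begin{proof}
The irregular values are handled by~\eqref{irregular}. For the second claim we may divide by $(A_1,A_0)$. A value with at least $2k$ prime factors then has a divisor $e \leq Z^{3/4}$ with $\Omega(e)=k$, and each such $e$ divides at most $2Z/e$ of the values. Finally,
\[ \sum_{e \leq Z:\, \Omega(e)=k} \frac1e \leq (2/3)^k \prod_{p \leq Z} \Big(1-\frac{3}{2p}\Big)^{-1} \ll (2/3)^k \log^2 Z. \qedhere\]
\end{proof}

\subsection{Planting a large value}

We will show that there is a constant $C$ such that
\begin{equation}\label{recursion}
\log B(s) \leq C \log B(C \log s)
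\end{equation}
for all large $s$. Iterating this $j+2$ times and then applying~\eqref{apriori} gives $\log B(s) \ll_j (\log_{j+2} s)^2$, and Proposition~\ref{slow} follows.

In proving~\eqref{recursion} we may assume that $B(s)$ is large. Choose a regular $n_0$ with $\Omega(n_0) \leq s$ and $|f(n_0)|=B(s)$, and set
$$ K \coloneqq h(f(n_0))-1 \asymp \log B(s).$$
With $Q$ as in~\eqref{Q-def}, introduce the scales
$$ R \coloneqq \max(s,Q), \qquad Y \coloneqq \exp(R^4).$$
We carry out the construction of Section~\ref{cancel-sec}, with $p_*$ given by Lemma~\ref{page}. Note that $p_* \nmid qW$, and that $\log(qW) \ll Q \log Q = o(R^2)$.

Write $n_0 = d_0\ell_0$ with $\ell_0 \mid n_0^\sharp$. Choose an integer $d$ of the same type as $d_0$, coprime to $W$, and with all prime factors at most $R^3$. Then $d = Y^{o(1)}$. We look for $n$ such that
$$m_* = d\ell, \qquad \ell \in (Y,2Y] \text{ prime}, \qquad \ell \equiv \ell_0 \pmod q;$$
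this forces $f(m_*) = f(n_0)$. These conditions place $\ell$ in one reduced class modulo $M \coloneqq qW/p_0$. Write $\ell = \ell_1+Mt$, where $\ell_1$ is a fixed integer and $t$ ranges over $Z \sim Y/M$ consecutive integers. By Lemma~\ref{page}, $\gg Z/R^4$ of these values of $t$ give primes.

Consider a pair $(p,h) \neq (p_0,K+1)$ with $p \in \mathcal P$ and $K<|h| \leq R^9$. We have
$$ p(m_p+h) = qWd\, t + A, \qquad A \coloneqq p_0 d \ell_1 + v, \qquad v \coloneqq u_{p,h}-u_0,$$
and $0<|v| \leq R^{14}$ by~\eqref{private}. The greatest common divisor of the two coefficients divides $q\,(d,v)\,(W,A)$. By~\eqref{coprime}, $(W,A)=p$ if $|h| \leq Q^3$, and in any case $\Omega(W) \leq 2Q$.

We apply Lemma~\ref{few} with $k = \lceil 100 \log R \rceil$ to each of these $O(R^{10})$ linear forms $m_p+h$, whose values have size $Z^{1+o(1)}$. In total there are $O(Z/R^{20})$ exceptional $t$. So we can choose the prime $\ell$ in such a way that all these $m_p+h$ are regular, and
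$$ \Omega(m_p+h) \leq C_1 \log R + 2Q\, 1_{|h|>Q^3}$$
for some constant $C_1$.

We insert this into~\eqref{identity}. By~\eqref{detect}, the distinguished term $\epsilon_{p_0}\theta_{K+1} f(n_0)$ is at distance $\gg 1$ from $\Z$. The terms with $|h|>R^9$ are negligible by~\eqref{truncate}, as is the right-hand side of~\eqref{identity}. Therefore
$$ 1 \ll Q e^{-\kappa K} B(C_1 \log R) + Q e^{-\kappa Q^3} \big( B(2C_1\log R) + B(4Q) \big).$$
The term involving $B(4Q)$ is negligible by~\eqref{apriori}, and $Q = e^{o(K)}$. It follows that
$$ \log B(2C_1 \log R) \geq \kappa K/2.$$
If $R=Q$, then~\eqref{apriori} bounds the left-hand side by $O(K/\log^2 K)$, which is absurd. So $R=s$, and~\eqref{recursion} follows.

\section{Integers of typical type}

For a large real number $L$, define the box
$$ \mathcal B_L \coloneqq \big\{ \vec k \in \Z^\Gamma : |k_\gamma - L/\phi| \leq \sqrt{L \log_2 L} \text{ for all } \gamma \in \Gamma \big\}.$$
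It contains $\vec\nu(n)$ for most $n$ of size $\exp(\exp L)$. Our goal in this section is the following statement.

\begin{proposition}\label{typical}
Let $L$ be large, and let $w \leq \log L$ be irregular. If $\vec k, \vec k' \in \mathcal B_L$ and $[\vec k] = [\vec k']$, then $F(w,\vec k) = F(w,\vec k')$.
\end{proposition}

Changing one coordinate by $\phi$ does not affect $[\vec k]$. By moving $\vec k$ towards $\vec k'$ in such steps, we reduce to the case $|k_\gamma - k'_\gamma| \leq \phi$ for all $\gamma$.

We use the non-pretentious case of~\cite[Theorem 3.1]{TT}, which reads as follows.

\begin{theorem}[Tao--Ter\"av\"ainen]\label{correlation}
There is an absolute constant $c>0$ with the following property. Let $X \geq 2$ and $1 \leq \mathcal L \leq \log X$. Let $g_1,g_2$ be multiplicative functions bounded in modulus by $1$, and suppose that
\begin{equation}\label{nonpret}
\sum_{p \leq X^2} \frac{1-\mathrm{Re}\big(g_1(p) \overline{\psi(p)} p^{-it}\big)}{p} \geq \log \mathcal L
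\end{equation}
for all $|t| \leq X^2$ and all Dirichlet characters $\psi$ of modulus at most $\log^{1/125} X$. Then there is a set $\mathcal E \subset [\sqrt X,X]$ with $\int_{\mathcal E} dt/t \ll \mathcal L^{-c} \log X$ such that
$$ \frac WN \sum_{\substack{N<n \leq 2N \\ n \equiv a \ (\mathrm{mod}\ W)}} g_1(n+h_1) g_2(n+h_2) \ll \mathcal L^{-c}$$
for all $N \in [\sqrt X,X] \setminus \mathcal E$ and all integers $W \geq 1$, $a$, $h_1 \neq h_2$ of size at most $\mathcal L^c$.
\end{theorem}

\subsection{Extracting a linear relation}

Set $X \coloneqq \exp(\exp L)$. We carry out the construction of Section~\ref{cancel-sec}, with $p_*$ arbitrary and with $K$ chosen so that $Q = (\log L)^{3/4+o(1)}$. Then
$$ W = L^{o(1)}, \qquad e^K = L^{o(1)}, \qquad \mathcal P \subset (\log L, L),$$
and $e^{-\kappa Q^3}$ is smaller than any fixed power of $1/L$.

Let $N \in [\sqrt X,X]$, and let $n \in (N,2N]$ with $n \equiv a \pmod W$. By~\eqref{irregular}, for all but $O(N^{2/3})$ such $n$, the numbers $m_p+h$ with $p \in \mathcal P$ and $|h| \leq \log^2 X$ are all regular. For these $n$, the double sum in~\eqref{identity} is $o(1)$, by~\eqref{tiny} and~\eqref{truncate}. Since it lies within $O(1/X)$ of an integer, it is in fact $O(1/X)$. We discard the terms with $|h|>Q^3$, apply~\eqref{fminus}, and solve for the distinguished term. This gives
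\begin{equation}\label{linear}
f(m_*) = -\epsilon_{p_0} \beta^{K+1} \sum_{\substack{p \in \mathcal P,\ K<|h| \leq Q^3 \\ (p,h) \neq (p_0,K+1)}} \epsilon_p \theta_h f^-(n+u_{p,h}) + O(L^{-2\phi}).
\end{equation}

Next we truncate $f^-$. Put $\tilde f(v) \coloneqq f^-(v)$ if
$$ v^\flat \leq L^{8\phi}, \qquad \omega(v^\sharp) \leq L^{8\phi}, \qquad |f^-(v)| \leq \log L,$$
and $\tilde f(v) \coloneqq 0$ otherwise. By~\eqref{irregular} and Markov's inequality, the first two conditions fail for only $O(NL^{-4\phi})$ integers $v \leq 3N$. For the $n$ under consideration, the third condition holds for every term in~\eqref{linear}, by~\eqref{tiny}.

Let $\Phi(n)$ be the main term of~\eqref{linear} with $f^-$ replaced by $\tilde f$. Then $|\Phi(n)| \leq L^{o(1)}$ for all $n$, and $f(m_*) = \Phi(n)+O(L^{-2\phi})$ with at most $NL^{-4\phi+o(1)}$ exceptions. For $\Psi \in \{1,\Phi\}$ define
$$ \rho_\Psi(\vec k) \coloneqq \frac WN \sum_{\substack{N<n \leq 2N \\ n \equiv a \ (\mathrm{mod}\ W)}} \Psi(n)\, 1_{m_*^\flat = w}\, 1_{\vec\nu(m_*) = \vec k}.$$
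On $\mathcal B_L$ we have $|F(w,\vec k)| \leq B(2L) \leq \log L$, and so
\begin{equation}\label{rho-identity}
\rho_\Phi(\vec k) = F(w,\vec k) \rho_1(\vec k) + O(L^{-\phi}) \qquad (\vec k \in \mathcal B_L).
\end{equation}

We claim that for some $N \in [\sqrt X,X]$ one has the smoothness bound
\begin{equation}\label{smooth}
|\rho_\Psi(\vec k) - \rho_\Psi(\vec k')| \leq L^{-\phi/2-1/4+o(1)} \qquad (\Psi \in \{1,\Phi\}),
\end{equation}
and that for every such $N$ one has the lower bound
\begin{equation}\label{lower}
\rho_1(\vec k) \geq L^{-\phi/2-o(1)}.
\end{equation}
Together with~\eqref{rho-identity}, these give $|F(w,\vec k)-F(w,\vec k')| \leq L^{-1/4+o(1)}$. As $F$ is integer-valued, Proposition~\ref{typical} will follow.

\subsection{The smoothness bound}

We use Fourier analysis on the torus $(\R/\Z)^\Gamma$. For $\alpha$ in this torus, the function
$$v \mapsto 1_{v^\flat = w}\, e(\alpha \cdot \vec\nu(v))$$
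is an average of functions $\pm g$, where $g$ is multiplicative, $|g| \leq 1$, and
\begin{equation}\label{g-def}
g(p) = e(\alpha_{p \bmod q}) \qquad (p \nmid q).
\end{equation}
Indeed, assign independent random signs to the prime powers exactly dividing $w$, let $g$ vanish on all remaining prime powers not covered by~\eqref{g-def}, and take the expectation of $g(w)g(v)$. The same applies to any other irregular number in place of $w$. Hence, by Fourier inversion, $\tilde f$ is an integral of multiplicative functions bounded by $1$, against a complex measure of total variation $L^{O(1)}$.

Put
$$\delta \coloneqq \frac{1}{4(\phi+1)}, \qquad \eta \coloneqq L^{-1/2+\delta}, \qquad \mathcal L \coloneqq \exp(L^\delta).$$
Call $\alpha$ \emph{major} if there is a character $\chi$ modulo $q$ with $|e(\alpha_\gamma)-\chi(\gamma)| \leq \eta$ for all $\gamma \in \Gamma$, and \emph{minor} otherwise.

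We check that for minor $\alpha$, every $g$ obeying~\eqref{g-def} satisfies~\eqref{nonpret}. Here we argue as in~\cite[\S 4.1]{TT}. The Vinogradov--Korobov zero-free region and Siegel's theorem give the standard estimate
$$ \sum_{\exp(\log^{3/4} X) < p \leq X} \frac{\psi'(p)}{p^{1+it}} = O(1)$$
for $|t| \leq X^2$ and characters $\psi'$ of modulus at most $q \log X$, provided that $\psi'$ is non-principal or $|t| \geq \log^{-1/2} X$. Expand~\eqref{g-def} into characters modulo $q$. We see that the sum in~\eqref{nonpret} is at least $L/4-O(1)$, unless $|t| < \log^{-1/2} X$ and $\chi\overline\psi$ is principal for some $\chi$ modulo $q$. In the remaining case we keep only the primes between $\exp(\log^{1/4} X)$ and $\exp(\log^{1/2} X)$. For these primes $\psi(p)=\chi(p)$, and the factors $p^{-it}$ can be removed at a total cost of $O(1)$. As $\alpha$ is minor, the sum is then at least
$$\frac{\eta^2}{2} \cdot \frac{L}{4\phi} - O(1) \geq L^\delta,$$
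as required.

Now consider the Fourier transform
$$ \hat\rho_\Psi(\alpha) \coloneqq \sum_{\vec k} \rho_\Psi(\vec k) e(\alpha \cdot \vec k) = \frac WN \sum_{\substack{N<n \leq 2N \\ n \equiv a \ (\mathrm{mod}\ W)}} \Psi(n)\, 1_{m_*^\flat=w}\, e(\alpha \cdot \vec\nu(m_*)).$$
By~\eqref{coprime} we have $g(m_*) = \overline{g(p_0)} g(n+u_0)$. By~\eqref{private}, the shifts occurring in $\Phi$ all differ from $u_0$. Thus $\hat\rho_\Psi(\alpha)$ is a combination, of total weight $L^{O(1)}$, of averages of the kind in Theorem~\ref{correlation}. (For $\Psi=1$, take $g_2=1$.) The modulus and the shifts have size $L^{o(1)}$. Hence, uniformly for minor $\alpha$,
$$ \frac{1}{\log X} \int_{\sqrt X}^X |\hat\rho_\Psi(\alpha)| \frac{dN}{N} \ll L^{O(1)} \mathcal L^{-c}.$$
By Fubini's theorem, we can choose $N$ so that the integral of $|\hat\rho_1|+|\hat\rho_\Phi|$ over the minor $\alpha$ is at most $L^{-\phi}$.

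The major $\alpha$ form a set of measure $O(\eta^\phi)$. On this set $|\hat\rho_\Psi(\alpha)| \leq L^{o(1)}$. Moreover
$$e(-\alpha \cdot \vec k) - e(-\alpha \cdot \vec k') \ll \eta$$
there, because $\vec k - \vec k'$ is bounded and $[\vec k]=[\vec k']$. Fourier inversion now gives
$$ |\rho_\Psi(\vec k)-\rho_\Psi(\vec k')| \ll L^{o(1)} \eta^{\phi+1} + L^{-\phi},$$
which is~\eqref{smooth}.

\subsection{The lower bound}

Let $i_\gamma \coloneqq k_\gamma - 1_{\gamma=1}$. We count only the integers $m_* = wy\ell$ of the following form. The factor $y \leq N^{1/4}$ is a product of distinct primes from $(L,N^{1/100}]$, with $i_\gamma$ of them in each class $\gamma$, and $\ell$ is a prime with $\ell \equiv 1 \pmod q$. Since $\mathcal P \subset (\log L,L)$, the product $wy$ is coprime to $W$. So for each $y$, the prime $\ell$ ranges over a reduced class modulo $qW/p_0$, in an interval whose length and endpoints are $\asymp N/(p_0wy)$. In particular $\ell > N^{1/2}$. The Siegel--Walfisz theorem gives
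\begin{equation}\label{y-sum}
\rho_1(\vec k) \gg \frac{1}{w \log N} \sum_y \frac1y.
\end{equation}

Let $\Lambda_\gamma$ be the sum of $1/p$ over the primes $p \in (L,N^{1/100}]$ in the class $\gamma$, so that $\Lambda_\gamma = L/\phi+O(\log_2 L)$. For each $\gamma$, draw $i_\gamma$ of these primes independently, with probabilities $1/(p\Lambda_\gamma)$. The logarithm of the product of all the primes drawn has expectation $(1/100+o(1)) \log N$, and a prime is repeated with probability $O(1/L)$. So the product is an admissible $y$ with probability at least $1/2$. By Stirling's formula,
$$ \sum_y \frac1y \geq \frac12 \prod_\gamma \frac{\Lambda_\gamma^{i_\gamma}}{i_\gamma!} \gg L^{-\phi/2} \prod_\gamma \exp\Big( \Lambda_\gamma - \frac{(i_\gamma-\Lambda_\gamma)^2}{\Lambda_\gamma} \Big) \geq e^L L^{-\phi/2} (\log L)^{-O(1)}.$$
Since $\log N \leq e^L$ and $w \leq \log L$, the bound~\eqref{lower} follows from~\eqref{y-sum}. This proves Proposition~\ref{typical}.

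\section{Conclusion of the argument}

\subsection{Comparing two regular integers}

We now pass from typical types to all regular ones.

\begin{proposition}\label{compare}
Let $K$ be a large integer, and let $n_1,n_2$ be regular with $\Omega(n_1),\Omega(n_2) \leq K$. Suppose that each prime $p \mid q$ satisfies one of the following:
\begin{itemize}
\item[(a)] $n_1/n_2 \in 1+q\Z_p$;
\item[(b)] $p^{v_p(n_1)} \geq qK$ and $p^{v_p(n_2)} \geq qK$.
\end{itemize}
Then $f(n_1)=f(n_2)$.
\end{proposition}

\begin{proof}
We construct integers $m_1,m_2$ of the same types as $n_1,n_2$, at whose neighbors $f$ takes the same values.

For $i=1,2$, pick a prime $\ell'_i \mid n_i^\sharp$. Choose $d_i$ of the same type as $n_i/\ell'_i$, such that all prime factors of $d_i$ not dividing $q$ lie in $(K^2,K^3]$. We will take $m_i = d_i\ell_i$, where $\ell_i$ is a large prime with $\ell_i \equiv \ell'_i \pmod q$. Then $f(m_i)=f(n_i)$. For $p \mid q$, the congruence on $\ell_i$ says exactly that $m_i \in n_i(1+q\Z_p)$.

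We impose further congruences at each prime $p \leq K^2$, other than the divisors of $q$ that satisfy (b). Let $U_p \coloneqq \Z_p^\times$ if $p \nmid q$, and $U_p \coloneqq n_1(1+q\Z_p) = n_2(1+q\Z_p)$ otherwise. This set meets more than $2K+1$ classes modulo $p^{3K}$. So there is $x_p \in U_p$ with $v_p(x_p+h)<3K$ for all $|h| \leq K$, and we require that
$$m_1 \equiv m_2 \equiv x_p \pmod{p^{4K}}.$$
All our conditions can be met by placing $\ell_i$ in a suitable reduced class modulo some $M \leq \exp(K^4)$.

Let $0<|h| \leq K$. At the primes just considered we have $(m_1+h)/(m_2+h) \in 1+p^K\Z_p$. At a prime satisfying (b), both $m_1+h$ and $m_2+h$ lie in $h(1+q\Z_p)$. Therefore $m_1+h$ and $m_2+h$ have the same $K^2$-smooth part $s_h \leq \exp(K^4)$, and
\begin{equation}\label{same-class}
\frac{m_1+h}{s_h} \equiv \frac{m_2+h}{s_h} \pmod q.
\end{equation}

Set $L \coloneqq \exp(\exp(K^5))$ and $Y \coloneqq \exp(\exp L)$. Choose $\ell_i$ uniformly at random from the primes of $(Y,2Y]$ in its class modulo $M$. By the Siegel--Walfisz theorem there are $\sim Y/(\varphi(M) \log Y)$ of them. We exclude three kinds of event.
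\begin{itemize}
\item For a given $0<|h| \leq K$, the probability that $p^2 \mid m_i+h$ for some $p>K^2$ is $O(K^{-2})$. Indeed, such a prime cannot divide $d_i$. The primes $p \leq Y^{1/4}$ are handled by the Brun--Titchmarsh inequality, and the larger ones account for only $O(Y^{3/4})$ values of $\ell_i$.
\item For given $0<|h| \leq K$ and $\gamma \in \Gamma$, consider the number of prime factors of $m_i+h$ in $(K^3,Y^{1/10}]$ that lie in the class $\gamma$. By the Bombieri--Vinogradov theorem, applied to the moduli $Mp$ and $Mpp'$, it has mean $L/\phi+O(K)$ and variance $O(L)$. Outside the previous event it equals $\nu_\gamma(m_i+h)+O(K^3)$. By Chebyshev's inequality, the further probability that $\vec\nu(m_i+h) \notin \mathcal B_L$ is $O(1/\log_2 L) = O(K^{-5})$.
\item By~\eqref{irregular}, the probability that $m_i+h$ is irregular for some $|h| \leq 2\log^2 Y$ is $O(Y^{-1/3})$.
\end{itemize}
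The total probability is $O(1/K)$, so we can fix $\ell_1,\ell_2$ avoiding all these events.

For $0<|h| \leq K$ we now have $(m_1+h)^\flat = (m_2+h)^\flat = s_h^\flat \leq \log L$. By~\eqref{same-class} we also have $[\vec\nu(m_1+h)] = [\vec\nu(m_2+h)]$. Proposition~\ref{typical} then gives
$$ f(m_1+h) = f(m_2+h) \qquad (0<|h| \leq K).$$
In addition, $|f(m_i+h)| \leq \log_6 Y \leq K$ for all $|h| \leq 2\log^2 Y$, by~\eqref{tiny}. Suppose that $\Delta \coloneqq f(m_1)-f(m_2)$ is non-zero. Then $r \coloneqq h(\Delta) \ll \log K$, and using~\eqref{truncate} we find that
$$ T(m_1-r)-T(m_2-r) = \Delta\theta_r + O(Ke^{-\kappa K/2}).$$
This is incompatible with~\eqref{tail} and~\eqref{detect}. So $\Delta=0$, as claimed.
\end{proof}

\subsection{Periodicity on the regular integers}

Let $\mathcal X \coloneqq \prod_{p \mid q} (\Z_p \setminus \{0\})$, and embed $\N$ diagonally in $\mathcal X$. By a \emph{cell} we mean an orbit of $\prod_{p \mid q}(1+q\Z_p)$ acting on $\mathcal X$ by multiplication. By Dirichlet's theorem, the cell of any point $x=(x_p)$ contains a regular integer $n$ with $\Omega(n) = 1+\sum_{p \mid q} v_p(x_p)$. Proposition~\ref{compare}, applied with $K$ sufficiently large, shows that $f$ takes a single value on the regular integers of each cell. Call this value $G(x)$.

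We claim that $G$ is periodic on $\N$. This is trivial if $q=1$, since there is then only one cell. Otherwise let $v_0$ be a large constant. Suppose that the largest valuation $v = v_p(x_p)$ among the coordinates of $x$ is at least $v_0$, and let $x'$ be obtained from $x$ by replacing $x_p$ with $p^{v-1}$. We apply Proposition~\ref{compare} with $K=v^2$, using (b) at $p$ and (a) at the other primes dividing $q$. This gives $G(x)=G(x')$.

Repeating this step, we may replace each coordinate $x_p$ of valuation at least $v_0$ by $p^{v_0-1}$, without changing the value of $G$. The cell of the resulting point depends only on $x$ modulo $q^{v_0+1}$. So $G$ has period $q^{v_0+1}$ on $\N$.

\subsection{The irregular integers}

The function $f-G$ has polynomial growth, is a factorization function modulo a power of $q$, and has sum in $\Q(\beta)$. Passing to a power of $q$ does not change the set of regular integers. After renaming and rescaling, we may therefore assume that $f$ is supported on the irregular integers. It remains to show that the support is finite.

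Suppose that it is infinite. It suffices to find arbitrarily large $X$, and $n \in [X,2X]$, such that
\begin{equation}\label{isolated}
f(n) \neq 0, \qquad f(n+h)=0 \quad (0<|h| \leq 2\log^2 X).
\end{equation}
Indeed, with $r \coloneqq h(f(n)) \ll \log X$, we then have $T(n-r) = f(n)\theta_r+o(1)$ by~\eqref{truncate}. This contradicts~\eqref{tail} and~\eqref{detect}.

If every element of the support is composed of primes dividing $q$, then~\eqref{isolated} follows from a theorem of Tijdeman~\cite{tijdeman}: any two such integers $3 \leq n<n'$ satisfy $n'-n \gg n/\log^{C} n$, for some $C$ depending on $q$.

Otherwise, let $j \geq 2$ be the least positive exponent with which a prime not dividing $q$ occurs in an element of the support. By varying that prime within its class modulo $q$, we see that the support has
\begin{equation}\label{many}
\gg X^{1/j}/\log X
\end{equation}
elements in $[X,2X]$ for all large $X$.

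Every element of the support has the form $uy^j$ with $u \in \mathcal U$. Here $\mathcal U$ is the set of integers in which the primes dividing $q$ have exponent less than $j$, and all other prime factors have exponent between $j+1$ and $2j-1$. The series $\sum_{u \in \mathcal U} u^{-\sigma}$ converges for $\sigma > 1/(j+1)$. Hence the number of integers $uy^j \leq 3X$ with $u \in \mathcal U$ and $u>X^{1/(4j)}$ is at most
$$ \sum_{u \in \mathcal U:\, u>X^{1/(4j)}} (3X/u)^{1/j} \ll X^{1/j-c_j}$$
for some $c_j>0$. The integers within $2\log^2 X$ of these are negligible in number compared with~\eqref{many}.

Next fix $u,u' \leq X^{1/(4j)}$ and $0<|h| \leq 2\log^2 X$, and consider the solutions of
$$ u'(y')^j = uy^j+h, \qquad X \leq uy^j \leq 2X.$$
They satisfy $y'/y = (u/u')^{1/j}(1+O(|h|/X))$, so $y'/y$ lies in an interval of length $O(X^{1/(4j)-1})$. Since $y \leq \sqrt{2X}$, distinct values of $y'/y$ differ by at least $1/(2X)$. As $h \neq 0$, each value comes from at most one solution. Thus there are $O(X^{1/(4j)})$ solutions. Summing over $u$, $u'$ and $h$ gives $O(X^{3/(4j)} \log^2 X)$, which is again negligible compared with~\eqref{many}.

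So some element of the support in $[X,2X]$ obeys~\eqref{isolated}. This contradiction shows that our original function agrees with a periodic function at all but finitely many integers, and Theorem~\ref{main} is proved.

\end{document}
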